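\documentclass[reqno,10pt]{amsart}
\usepackage{amsmath,amssymb,enumerate}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\newcommand{\R}{\mathbb{R}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\pd}{\partial}
\newcommand{\eps}{\varepsilon}
\newcommand{\im}{\operatorname{Im}}
\newcommand{\norm}[1]{\|#1\|}
\newcommand{\jap}[1]{\langle #1\rangle}
\renewcommand{\leq}{\leqslant}
\renewcommand{\geq}{\geqslant}
\allowdisplaybreaks

\begin{document}
\title[Energy bounds for time-periodic potentials]{Uniformly bounding the energy of the Schr\"odinger equation with a time-periodic potential}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We consider the Schr\"odinger equation in $\R^d$, $d\geq1$, with a real time-periodic potential of arbitrary size. Assuming that the potential and its spatial derivatives are $O(|x|^{-\rho})$ for some $\rho>2$, we prove that the Sobolev norms of all solutions are bounded uniformly in time. No condition is imposed on Floquet eigenvalues or threshold resonances. The decay rate is optimal: in every dimension there is a smooth time-periodic potential, which is $O(|x|^{-2})$ with all its derivatives, such that the energy of a generic smooth solution tends to infinity.
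\end{abstract}

\maketitle

\section{Introduction}

\subsection{Statement of the problem}
Let $d\geq1$ and let $V\in L^\infty(\R\times\R^d;\R)$ be periodic in time. By scaling we may take the period equal to $2\pi$. We consider the Cauchy problem
\begin{equation}\label{eq}
\left\{\begin{array}{ll}
(i\pd_t+\Delta-V(t,x))u=0 & \mbox{in }\R\times\R^d,\\
u(0,\cdot)=u_0 & \mbox{in }\R^d.
\end{array}\right.
\end{equation}
For $u_0\in L^2=L^2(\R^d)$ it has a unique solution $u(t)=U(t)u_0$ in $C(\R;L^2)$. The operators $U(t)$ are unitary and satisfy $U(t+2\pi)=U(t)U(2\pi)$. The energy is not conserved, and we want to decide whether the potential can transfer an unlimited amount of it to the particle. More precisely, we ask for which spatially decaying potentials the estimate
\begin{equation}\label{bound}
\sup_{t\in\R}\norm{U(t)u_0}_{H^s}\leq C\norm{u_0}_{H^s},\quad u_0\in H^s,
\end{equation}
holds. The case $s=1$ is the boundedness of the energy.

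Formally, the time derivative of the energy is $\int\pd_tV|u|^2dx$. This is integrable in time if the local mass of $u$ is. There are two obstructions to such local decay. The operator $U(2\pi)$ may have eigenvalues, which are embedded in its continuous spectrum. It may also have a threshold resonance, that is, \eqref{eq} may have a time-periodic solution which does not radiate but is not square integrable. This already happens for $V=0$ and $d=1$. Slow waves then stay near the potential for arbitrarily long times, during which they are coupled to arbitrarily high frequencies.

\subsection{What is known so far}
The $L^2$ theory of \eqref{eq} goes back to Yajima \cite{Y1} and Howland \cite{Ho}, who proved existence and completeness of the wave operators for short-range time-periodic potentials by means of the Floquet operator. M{\o}ller and Skibsted \cite{MS} obtained integrated local decay away from thresholds and eigenvalues. For $d=3$, Galtbayar, Jensen and Yajima \cite{GJY} derived large time expansions of solutions in weighted spaces, and for $d\geq3$ Goldberg \cite{Go} proved Strichartz estimates in the absence of resonances.

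A weak form of energy boundedness was introduced by Enss and Veseli\'c \cite{EV}. It requires that the $L^2$ norm of the part of $u(t)$ with frequency larger than $N$ tend to zero as $N\to\infty$, uniformly in $t$. Huang and Lavine \cite{HL} gave sufficient conditions for it in the case of repulsive potentials. Recently Skibsted \cite{Sk} used a property of this kind to characterize the range of the wave operators, also for $N$-body systems. This property gives no control of any Sobolev norm. Enss, Kostrykin and Schrader \cite{EKS} bounded the $H^1$ norm for $t\geq0$, for data in a total subset of the range of the outgoing wave operator, with a constant depending on the datum.

For smooth localized potentials with arbitrary time dependence, Bourgain \cite{Bo} proved that Sobolev norms grow at most like $t^\eps$ for each $\eps>0$, and that this factor cannot be removed in general. He also obtained \eqref{bound} for small potentials. Yajima \cite{Y2} extended the latter result to small singular potentials and to $N$-body systems, in dimension $d\geq3$. Propagation of higher regularity for localized time-dependent potentials, periodic ones included, is also studied in the recent preprint \cite{So}.

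\subsection{Main results}
We write $\jap x=(1+|x|^2)^{1/2}$. Our first result is as follows.

\begin{theorem}\label{t1}
Let $d\geq1$, $\rho>2$ and $k\in\{0,1,2,\ldots\}$. Let $V$ be real-valued, measurable and $2\pi$-periodic in time, and assume that
\begin{equation}\label{hyp}
\jap x^{\rho}\pd_x^\alpha V\in L^\infty(\R\times\R^d),\quad|\alpha|\leq k.
\end{equation}
Then \eqref{bound} holds for all $s\in[0,k+\frac12]$, with a constant $C$ depending only on $V$, $d$ and $k$.
\end{theorem}

The second result shows that the condition $\rho>2$ cannot be relaxed. We denote by $H^\infty$ the Fr\'echet space $\bigcap_sH^s$ and by $\cS$ the Schwartz space, and we set $\T=\R/2\pi\mathbb Z$.

\begin{theorem}\label{t2}
Let $d\geq1$.
\begin{enumerate}[a)]
\item There is $V\in C^\infty(\T\times\R^d;\R)$ with $|\pd_t^a\pd_x^\alpha V|\leq C_{a,\alpha}\jap x^{-2}$ for all $a,\alpha$, such that for all $u_0$ in a residual subset of $H^\infty$,
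\begin{equation}\label{growth}
\lim_{t\to+\infty}\norm{U(t)u_0}_{H^s}=+\infty\quad\mbox{for every }s>0.
\end{equation}
\item For every $\rho\in(1,2)$ there is a real potential $V=Q(x)+W(t,x)$, with $|\pd^\alpha Q|\leq C_\alpha\jap x^{-\rho-|\alpha|}$ for all $\alpha$ and $W\in C^\infty(\T;\cS)$, such that \eqref{growth} holds for all $u_0$ in a residual subset of $\cS$.
\end{enumerate}
\end{theorem}

\subsection{Brief comments and outline}
Theorem \ref{t1} needs no smallness, sign or spectral condition, and no regularity in time. We are not aware of an earlier proof of \eqref{bound} in this generality, nor of an earlier example of \eqref{growth} with a smooth short-range time-periodic potential. The two theorems show that the critical decay rate for \eqref{bound} is $|x|^{-2}$, whereas for scattering in $L^2$ it is $|x|^{-1}$. The constant in Theorem \ref{t1} comes from a compactness argument and is not explicit. Locally singular potentials are not treated.

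We mention two consequences of Theorem \ref{t1}. Taking limits along $t\in2\pi\mathbb Z$, we see that the wave operators and their adjoints are bounded on $H^s$. Moreover, \eqref{bound} holds for a static potential $V_0$ obeying \eqref{hyp} and placed in a spatially constant, time-periodic electric field of zero mean and arbitrary strength. Indeed, a Galilean transformation which is uniformly bounded on $H^s$ reduces this model to the potential $V_0(x+c(t))$ with $c$ periodic, see \cite[Section 1.2]{Sk}.

In Section \ref{s2} we prove a resolvent estimate for the Floquet operator which is valid at every quasi-energy, modulo a finite dimensional space. Away from the threshold we rely on Agmon's method \cite{Ag}, and at the threshold we combine it with a blow-up argument. In Section \ref{s3} we deduce local decay modulo slowly modulated Floquet states, and we obtain \eqref{bound} from local smoothing, a tool also used in \cite{Bo}. In Section \ref{s4} we construct geometric optics (GO) solutions describing the emission of a fast beam by a bound state. This is a quantitative version of the classical mechanism of ionization by Fermi's golden rule, for which we refer to \cite{SW}. Theorem \ref{t2} is proved in Section \ref{s5}.

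\section{Analysis of the Floquet operator}\label{s2}

We fix a radial function $\chi\in C_c^\infty(\R^d;[0,1])$, equal to $1$ for $|x|\leq1$ and to $0$ for $|x|\geq2$, and we put $\chi_R=\chi(\cdot/R)$. We set $H^m_r=\jap x^{-r}H^m$, $L^2_r=H^0_r$ and $\cH_r=L^2(\T;L^2_r)$, where $\T$ has measure one. The norms of $L^2_r$ and $\cH_r$ are both written $\norm\cdot_r$, and the index is dropped when $r=0$. The scalar product $(\cdot,\cdot)$ is linear in its first argument. Fourier multipliers with classical symbols of order $-j$ map $H^m_r$ into $H^{m+j}_r$.

In this section and the next, $V$ is as in Theorem \ref{t1} and we fix $\sigma$ and $\tau$ such that
$$1<\sigma<\tfrac32,\qquad2\sigma\leq\rho,\qquad\tfrac12<\tau<\tfrac\sigma2.$$
The operators $K_0=-i\pd_t-\Delta$ and $K=K_0+V$ are self-adjoint in $\cH$ on the domain $D(K)=\{u\in\cH;\ K_0u\in\cH\}$. If $u=\sum_ne^{-int}u_n(x)$, then $K_0-\mu$ acts on the mode $u_n$ as $-\Delta-(n+\mu)$.

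Let $\mu\in[-\frac12,\frac12]$. We split $u=u^\flat+u^\sharp$, where $u^\flat$ is the time average of $u$ if $\mu=0$, and $u^\flat=0$ otherwise. Thus $|n+\mu|$ is bounded below by a positive constant on the modes of $u^\sharp$. We introduce the space of Floquet states
$$\cN_\mu=\{\psi\in\cH_{-\sigma};\ (K-\mu)\psi=0\mbox{ in the sense of distributions, and }\psi^\sharp\in\cH\}.$$
The purpose of this section is to prove the following estimate.

\begin{prop}\label{p1}
Let $\mu\in[-\frac12,\frac12]$. The space $\cN_\mu$ is finite dimensional. Let $\Pi$ be the orthogonal projection of $\cH_{-\sigma}$ onto $\cN_\mu$. There are $r_\mu,C>0$ such that
\begin{equation}\label{res}
\norm{u-\Pi u}_{-\sigma}+|z|^{\sigma/2}\norm{\Pi u}_{-\sigma}\leq C(\im z)^{-1/2}\norm{(K-\mu-z)u}
\end{equation}
whenever $u\in D(K)$, $|z|\leq r_\mu$ and $\im z>0$.
\end{prop}

The proof is given in Section \ref{s23}, after some lemmas on the free operator and on $\cN_\mu$.

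\subsection{Estimates for the free operator}
Put $R_0(\zeta)=(-\Delta-\zeta)^{-1}$. We use the following classical facts, see \cite[Theorems 3.2 and 4.1, and Appendix A]{Ag}.

\begin{enumerate}[({A}1)]
\item For each $c>0$ we have, uniformly for $\im\zeta>0$ and $|\zeta|\geq c$,
$$|\zeta|^{1/2}\norm{R_0(\zeta)g}_{-\tau}+\norm{\nabla R_0(\zeta)g}_{-\tau}\leq C\norm g_\tau.$$
\item As $\zeta\to E\in\R\setminus\{0\}$ with $\im\zeta>0$, $R_0(\zeta)$ converges in operator norm to a compact operator $R_0(E+i0):L^2_\tau\to L^2_{-\tau}$.
\item If $E\neq0$, $g\in L^2_\sigma$ and $\im(R_0(E+i0)g,g)=0$, then $\norm{R_0(E+i0)g}_{H^1_{\sigma-1}}\leq C_E\norm g_\sigma$.
\end{enumerate}
For $E>0$ the condition in (A3) says that $\hat g$ vanishes on the sphere $|\xi|^2=E$. For $E<0$ the statement is elementary.

\begin{lemma}\label{l1}
a) Let $c>0$. If $E\in\R$, $|E|\geq c$, $\phi\in L^2$ and $g=(-\Delta-E)\phi\in L^2_\sigma$, then
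$$|E|^{1/2}\norm\phi_{\sigma-1}+\norm{\nabla\phi}_{\sigma-1}\leq C\norm g_\sigma,$$
where $C$ is independent of $E$.

b) If $v\in L^2_{-\sigma}$ and $\Delta v\in L^2_{2-\sigma}$, then $\norm v_{-\sigma}\leq C\big(\norm{\Delta v}_{2-\sigma}+\norm v_{L^2(|x|<3)}\big)$.
\end{lemma}

\begin{proof}
a) As $\eps\downarrow0$, $R_0(E+i\eps)g=\phi+i\eps R_0(E+i\eps)\phi$ tends to $\phi$ in $L^2$. Hence $\phi=R_0(E+i0)g$, and $(\phi,g)$ is real. Put $\kappa=|E|^{1/2}$. Rescaling (A3) from the energy $\pm1$, we obtain
$$\kappa^2\norm{\jap{\kappa x}^{\sigma-1}\phi}+\kappa\norm{\jap{\kappa x}^{\sigma-1}\nabla\phi}\leq C\norm{\jap{\kappa x}^\sigma g}\leq C\kappa^\sigma\norm g_\sigma.$$
Division by $\kappa^\sigma$ gives the claim in the region $|x|\geq1$. In the unit ball it follows from (A1).

b) We use a classical inequality of Rellich type. Put $|x|=e^s$. On spherical harmonics of degree $l$ (on even and odd functions if $d=1$), the operator $|x|^2\Delta$ equals $(\pd_s-l)(\pd_s+l+d-2)$. The number $\nu=\sigma-d/2$ is not an integer, so conjugation by $e^{\nu s}$ and Plancherel's formula in $s$ yield
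$$\norm{|x|^{-\sigma}f}\leq\operatorname{dist}(\nu,\mathbb Z)^{-2}\norm{|x|^{2-\sigma}\Delta f}$$
for all $f\in H^2$ with compact support in $\R^d\setminus\{0\}$. We apply this to $(\chi_R-\chi)v$. The interior elliptic estimate bounds $[\Delta,\chi]v$ by the right hand side of the claim. Its rescaled version shows that $\norm{[\Delta,\chi_R]v}_{2-\sigma}\to0$ as $R\to\infty$.
\end{proof}

\begin{lemma}\label{l2}
Let $z_j\to0$ with $\eps_j=\im z_j>0$. Let $u_j=u_j^\sharp\in D(K)$ satisfy
$$(K_0-\mu-z_j)u_j=f_j+g_j+h_j,$$
where $(g_j)$ is bounded in $\cH_\sigma$ and
$$\eps_j^{1/2}\norm{u_j}+\eps_j^{-1/2}\norm{f_j}+\norm{h_j}_\tau\to0.$$
Then a subsequence of $(u_j)$ converges in $\cH_{-\tau}$ to an element of $\cH$.
\end{lemma}

\begin{proof}
We may replace $f_j,g_j,h_j$ by their $\sharp$ parts. Let $\mathcal R_j$ be the restriction of $(K_0-\mu-z_j)^{-1}$ to the $\sharp$ modes. By (A1) it is uniformly bounded from $\cH_\tau$ to $\cH_{-\tau}$, whence
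$$\eps_j\norm{\mathcal R_jh}^2=\eps_j\norm{\mathcal R_j^*h}^2=\im(\mathcal R_jh,h)\leq C\norm h_\tau^2.$$
By duality, $\norm{\mathcal R_jf}_{-\tau}\leq C\eps_j^{-1/2}\norm f$. Therefore $\norm{\mathcal R_j(f_j+h_j)}_{-\tau}+\eps_j^{1/2}\norm{\mathcal R_j(f_j+h_j)}\to0$, and we may assume $f_j=h_j=0$.

Extract a subsequence such that $g_j\rightharpoonup g$ in $\cH_\sigma$. By (A2), the $n$-th mode $u_{j,n}$ converges in $L^2_{-\tau}$ to $u_n=R_0(n+\mu+i0)g_n$. By (A1), the modes with $|n|>N$ contribute $O(N^{-1/2})$ to $\norm{u_j}_{-\tau}$. Thus $(u_j)$ converges in $\cH_{-\tau}$. Finally $\im(u_n,g_n)=\lim_j\eps_j\norm{u_{j,n}}^2=0$. Hence $u_n\in L^2$ by (A3), and $\sum_n\norm{u_n}^2\leq C\norm g_\sigma^2$ by Lemma \ref{l1} a).
\end{proof}

\subsection{Floquet states}

\begin{lemma}\label{l3}
The space $\cN_\mu$ is finite dimensional. Its elements satisfy
\begin{equation}\label{N1}
\norm{\psi^\sharp}_{\sigma-1}+\norm{\nabla\psi^\sharp}_{\sigma-1}+\norm{V\psi}_\sigma\leq C\norm\psi_{-\sigma},
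\end{equation}
as well as $\psi^\sharp\in L^2(\T;H^{k+1}_{\sigma-1})$ and $V\psi\in L^2(\T;H^k_\sigma)$.
\end{lemma}

\begin{proof}
We have $\norm{V\psi}_\sigma\leq C\norm\psi_{-\sigma}$. Lemma \ref{l1} a), applied to each mode of $\psi^\sharp$, gives \eqref{N1}. Because of the factor $|E|^{1/2}$ and of Rellich's theorem, it also shows that $\psi\mapsto\psi^\sharp$ sends the unit ball of $\cN_\mu$ to a precompact subset of $\cH_{-\sigma}$.

Since $\Delta\psi^\flat=(V\psi)^\flat$, this ball is precompact in $L^2_{\rm loc}$. It is therefore precompact in $\cH_{2-3\sigma}$, as $2-3\sigma<-\sigma$. Lemma \ref{l1} b) gives $\norm{\psi^\flat}_{-\sigma}\leq C\norm\psi_{2-3\sigma}$ on $\cN_\mu$. Hence the ball is precompact in $\cH_{-\sigma}$ and $\dim\cN_\mu<\infty$.

Suppose that $\psi\in L^2(\T;H^m_{-\sigma})$ and $\psi^\sharp\in L^2(\T;H^m)$ for some $m\leq k$, as is the case for $m=0$. Then $V\psi\in L^2(\T;H^m_\sigma)$. Lemma \ref{l1} a), applied to the derivatives of order at most $m$, gives $\psi^\sharp\in L^2(\T;H^{m+1}_{\sigma-1})$. Elliptic regularity gives $\psi^\flat\in H^{m+2}_{-\sigma}$. The last two assertions follow by induction.
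\end{proof}

In the plane we need some information on the logarithmic growth of $\psi^\flat$.

\begin{lemma}\label{l4}
Let $d=2$ and $\mu=0$, and let $M_\psi(r)$ be the mean of $\psi^\flat$ over the circle $|x|=r$. There are linear forms $A$, $B$ on $\cN_0$ such that
$$|M_\psi(r)-A(\psi)\log r-B(\psi)|\leq Cr^{1-\sigma}\norm{1_{|x|>r}\psi}_{-\sigma},\quad r\geq1,\ \psi\in\cN_0.$$
Moreover, either $A=0$ or $B$ is a constant multiple of $A$.
\end{lemma}

\begin{proof}
Put $h=(V\psi)^\flat\in L^2_\sigma$ and $A(\psi)=\frac1{2\pi}\int h$. The function $\psi^\flat-\frac1{2\pi}\log|\cdot|*h$ is harmonic and belongs to $L^2_{-\sigma}$, so it is a constant $B(\psi)$. Averaging over the circle gives
$$M_\psi(r)=B(\psi)+A(\psi)\log r+\frac1{2\pi}\int_{|x|>r}\log\frac{|x|}r\,h(x)dx,$$
and the estimate follows from the Cauchy--Schwarz inequality.

Let $\psi'\in\cN_0$ and $h'=(V\psi')^\flat$. In the identity $(V\psi,\psi')=(\psi,V\psi')$ the $\sharp$ parts cancel, because $(V\psi)^\sharp=-K_0\psi^\sharp$ and $K_0$ is symmetric. Thus $(h,\psi'^\flat)=(\psi^\flat,h')$. The logarithmic kernel being symmetric, this reads $A(\psi)\overline{B(\psi')}=B(\psi)\overline{A(\psi')}$. If $A\neq0$, we conclude by choosing $A(\psi')=1$.
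\end{proof}

\subsection{Completion of the proof of Proposition \ref{p1}}\label{s23}
We write
$$L=|z|^{-1/2},\quad\eps=\im z,\quad\psi=\Pi u,\quad w=u-\psi,\quad f=(K-\mu-z)u,\quad\delta=\eps^{-1/2}\norm f.$$
For $L\geq1$ we have $L^{-\sigma}\norm\psi_{-\sigma}\leq C\norm{(L+|x|)^{-\sigma}\psi}$. Hence, if \eqref{res} fails, there is a sequence of pairs $(u,z)$ such that
\begin{equation}\label{c0}
L\to\infty,\qquad\delta\to0,\qquad\norm w_{-\sigma}+\norm{(L+|x|)^{-\sigma}\psi}=1.
\end{equation}
We omit the index of the sequence and pass to subsequences freely. Since $\norm\psi_{-\sigma}\leq\norm u\leq\eps^{-1}\norm f$, we have for each fixed $\theta>0$
\begin{equation}\label{c1}
\norm f\leq\frac\delta L,\quad\eps^{1/2}\big(\norm u+\norm\psi_{-\sigma}\big)\leq2\delta,\quad\norm\psi_{-\sigma}\leq CL^\sigma,\quad\norm{1_{|x|>\theta L}\psi}_{-\sigma}\leq C_\theta.
\end{equation}
The last two bounds also hold for $u$.

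\medskip\noindent 1) We first show that $w$ tends to zero locally. Put $\tilde\psi=\chi_{L^2}\psi^\sharp$. As $\sigma-1<\tau<\sigma/2$, it follows from \eqref{N1} and \eqref{c1} that
\begin{equation}\label{c2}
\norm{(1-\chi_{L^2})V\psi}_\tau+\norm{[\Delta,\chi_{L^2}]\psi^\sharp}_\tau+|z|\norm{\tilde\psi}_\tau\leq CL^{2\tau-\sigma}\to0,
\end{equation}
and that $\norm{\psi^\sharp-\tilde\psi}_{-\tau}\leq CL^{2-2\tau-\sigma}\to0$. We have
$$(K_0-\mu-z)(u^\sharp-\tilde\psi)=f^\sharp-(Vw)^\sharp+\Big([\Delta,\chi_{L^2}]\psi^\sharp+z\tilde\psi-(1-\chi_{L^2})(V\psi)^\sharp\Big)$$
and $\eps^{1/2}\norm{u^\sharp-\tilde\psi}\leq C\delta$. By Lemma \ref{l2}, $w^\sharp$ converges in $\cH_{-\tau}$ to an element of $\cH$.

Further, $(K-\mu)w=f+zu$ tends to zero in $\cH_{-\sigma}$, because $\norm{zu}_{-\sigma}\leq CL^{\sigma-2}$. So the weak limit of $w$ in $\cH_{-\sigma}$ belongs to $\cN_\mu$. It is also orthogonal to $\cN_\mu$, hence zero. Since $\Delta w^\flat$ is bounded in $L^2_{\rm loc}$, we conclude that
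\begin{equation}\label{c3}
\norm{w^\sharp}_{-\tau}\to0\quad\mbox{and}\quad\norm w_{-r}\to0\ \mbox{ for every }r>\sigma.
\end{equation}

\medskip\noindent 2) Next we test the equation against a truncation of $\psi$. Fix $\ell\geq1$ and put $\phi=\chi_{\ell L}\psi^\flat+\tilde\psi\in D(K)$. Then $\norm\phi\leq C_\ell L^\sigma$ and
$$(K-\mu)\phi=-[\Delta,\chi_{\ell L}]\psi^\flat-[\Delta,\chi_{L^2}]\psi^\sharp+e,$$
where
$$e=(1-\chi_{\ell L})(V\psi)^\flat+(1-\chi_{L^2})(V\psi)^\sharp-V(\psi-\phi).$$
The function $e$ is supported in $|x|\geq L$. By \eqref{c1} we have $\norm e_\sigma\leq C$, $(u,e)=O(1)$ and $(f,\phi)=O(L^{\sigma-1})$. Moreover,
$$z(u^\sharp,\tilde\psi)+(u^\sharp,[\Delta,\chi_{L^2}]\psi^\sharp)=z\norm{\psi^\sharp}^2+o(1).$$
Indeed, the contribution of $w^\sharp$ tends to zero by \eqref{c2}--\eqref{c3}, and that of $\psi^\sharp$ differs from $z\norm{\psi^\sharp}^2$ by $O(L^{-2}L^{-4(\sigma-1)}L^{2\sigma})=O(L^{2-2\sigma})$, by \eqref{N1}. Inserting these bounds in $z(u,\phi)=(u,(K-\mu)\phi)-(f,\phi)$, we get
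\begin{equation}\label{c4}
z\norm{\psi^\sharp}^2+z(u^\flat,\chi_{\ell L}\psi^\flat)+(u^\flat,[\Delta,\chi_{\ell L}]\psi^\flat)=o(L^{2\sigma-2}).
\end{equation}
If $\mu\neq0$, this says that $L^{-\sigma}\norm\psi\to0$, which together with \eqref{c3} contradicts \eqref{c0}. From now on $\mu=0$.

\medskip\noindent 3) We rescale the threshold mode by setting
$$X(y)=L^{d/2-\sigma}u^\flat(Ly),\qquad Y(y)=L^{d/2-\sigma}\psi^\flat(Ly),\qquad\zeta=L^2z\to\zeta_\infty,\quad|\zeta_\infty|=1.$$
By \eqref{c0}, $X$ and $Y$ are bounded in $L^2_{-\sigma}$, with weak limits $X_\infty$ and $Y_\infty$, and
\begin{equation}\label{c5}
\norm{(L^{-1}+|y|)^{-\sigma}(X-Y)}\leq1.
\end{equation}
They solve $(-\Delta-\zeta)X=F-G$ and $\Delta Y=G'$, where $F$, $G$, $G'$ are obtained from $L^2f^\flat$, $L^2(Vu)^\flat$, $L^2(V\psi)^\flat$ by the same rescaling. From \eqref{c1} we obtain
\begin{gather}
(\im\zeta)^{1/2}\norm X+(\im\zeta)^{-1/2}\norm F\leq2L^{1-\sigma}\delta\to0,\label{c6}\\
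\norm{|y|^\sigma G}_{L^2(|y|>\theta)}+\norm{|y|^\sigma G'}_{L^2(|y|>\theta)}\leq C_\theta L^{2-2\sigma}\to0.\label{c7}
\end{gather}
Thus $X$ and $Y$ converge in $H^1_{\rm loc}(\R^d\setminus\{0\})$, and
\begin{equation}\label{c8}
(\Delta+\zeta_\infty)X_\infty=\Delta Y_\infty=0\ \mbox{ in }\R^d\setminus\{0\},\qquad|y|^{-\sigma}(X_\infty-Y_\infty)\in L^2.
\end{equation}
We claim that
\begin{equation}\label{c9}
X_\infty\in L^2\quad\mbox{and}\quad\norm{(1-\chi)(X-X_\infty)}_{-\sigma}\to0.
\end{equation}
If $\zeta_\infty\notin\R$, then $\norm X\to0$ by \eqref{c6}. If $\zeta_\infty=\pm1$, we apply Lemma \ref{l2} to $e^{\mp it}(1-\chi)X$, with spectral parameter $\zeta\mp1$. This is legitimate by \eqref{c6}--\eqref{c7}, since $[\Delta,\chi]X$ is bounded in $L^2_\sigma$.

By \eqref{c5}, $X-Y$ converges strongly in $L^2_{\rm loc}(\R^d)$. The sequence $Y$ may concentrate at the origin, and we put
$$m=\lim\Big(L^{-2\sigma}\norm{\psi^\sharp}^2+\norm{Y-Y_\infty}^2_{L^2(|y|<1)}\Big)\geq0.$$
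Dividing \eqref{c4} by $L^{2\sigma-2}$ and passing to the limit, we find
\begin{equation}\label{c10}
\zeta_\infty\big(m+(X_\infty,\chi_\ell Y_\infty)\big)+(X_\infty,[\Delta,\chi_\ell]Y_\infty)=0,\quad\ell\geq1.
\end{equation}

\medskip\noindent 4) We prove that $X_\infty=0$. Only the case $\zeta_\infty=\pm1$ remains to be considered. By \eqref{c8}, $(|\xi|^2-\zeta_\infty)\hat X_\infty$ is a polynomial $p$. Since $X_\infty\in L^2$, either $p=0$ or $\deg p<2-d/2$. This settles the case $d\geq4$. If $\zeta_\infty=1$, then $p$ is affine and must vanish on the unit sphere, so $p=0$.

Let $\zeta_\infty=-1$ and $d\leq3$. The form of $X_\infty$ is given by the bound on $\deg p$. The form of $Y_\infty$ is found by expanding in spherical harmonics and using $Y_\infty\in L^2_{-\sigma}$ with $\sigma<3/2$.

a) If $d=1$, then $X_\infty=a_\pm e^{-|y|}$ and $Y_\infty=b_\pm$ for $\pm y>0$. If $d=3$, then $X_\infty=a|y|^{-1}e^{-|y|}$ and $Y_\infty=b|y|^{-1}$. The last condition in \eqref{c8} forces $a_\pm=b_\pm$, respectively $a=b$. Hence $(X_\infty,Y_\infty)>0$ unless $X_\infty=0$. On the other hand, letting $\ell\to\infty$ in \eqref{c10} gives $(X_\infty,Y_\infty)=-m\leq0$.

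b) If $d=2$, then $X_\infty$ is a multiple of the Green function of $1-\Delta$, and $Y_\infty=a\log|y|+b$. By Lemma \ref{l4} and \eqref{c1}, the mean of $Y$ over a fixed circle $|y|=r$ is
$$L^{1-\sigma}\big(A(\psi)\log r+A(\psi)\log L+B(\psi)\big)+o(1).$$
Hence $L^{1-\sigma}A(\psi)\to a$ and $L^{1-\sigma}(A(\psi)\log L+B(\psi))\to b$. Since $A=0$ or $B$ is a fixed multiple of $A$, we get $a=0$. So $Y_\infty$ is constant. The Green function being unbounded at the origin, \eqref{c8} yields $X_\infty=0$.

In all cases \eqref{c10} now gives $m=0$. Therefore $Y$, and with it $X$, converges strongly in $L^2_{\rm loc}(\R^d)$. In view of \eqref{c9}, we have
\begin{equation}\label{c11}
L^{-\sigma}\norm{\psi^\sharp}+\norm X_{-\sigma}+\norm X_{H^1(1<|y|<2)}\to0.
\end{equation}

\medskip\noindent 5) It remains to control $w^\flat$ at intermediate scales. The function $v=\chi_Lu^\flat-\psi^\flat$ satisfies
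$$-\Delta v=\chi_L\big(f^\flat+zu^\flat-(Vw)^\flat\big)-[\Delta,\chi_L]u^\flat+(1-\chi_L)(V\psi)^\flat.$$
By \eqref{c1}, \eqref{c3} and \eqref{c11},
$$\norm{\Delta v}_{2-\sigma}\leq C\Big(L^{1-\sigma}\delta+\norm X_{-\sigma}+\norm w_{2-3\sigma}+\norm X_{H^1(1<|y|<2)}+L^{2-2\sigma}\Big)\to0.$$
Since $v=w^\flat$ for $|x|<L$, Lemma \ref{l1} b) and \eqref{c3} give $\norm v_{-\sigma}\to0$. We also have $\norm{v-w^\flat}_{-\sigma}\leq C\norm X_{-\sigma}\to0$. Thus $\norm w_{-\sigma}\to0$, and
$$\norm{(L+|x|)^{-\sigma}\psi}\leq L^{-\sigma}\norm{\psi^\sharp}+\norm X_{-\sigma}+\norm{w^\flat}_{-\sigma}\to0.$$
This contradicts \eqref{c0} and proves Proposition \ref{p1}.

\section{Proof of the estimate \eqref{bound}}\label{s3}

We first translate Proposition \ref{p1} into a decomposition of the solutions to \eqref{eq}.

\subsection{Local decay modulo Floquet states}

\begin{lemma}\label{l5}
There are finitely many $\mu_j\in[-\frac12,\frac12]$ and $\psi_j\in\cN_{\mu_j}$ with the following property. For each $u_0\in L^2$ we have
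\begin{equation}\label{dec}
U(t)u_0=\sum_ja_j(t)e^{-i\mu_jt}\psi_j(t)+v(t),
\end{equation}
where the scalar functions $a_j$ are smooth and
\begin{equation}\label{dec2}
\norm v_{L^2(\R;L^2_{-\sigma})}+\sum_j\Big(\norm{a_j}_{L^\infty(\R)}+\sup_{h>0}h^{-\sigma/2}\norm{a_j(\cdot+h)-a_j}_{H^1(\R)}\Big)\leq C\norm{u_0}.
\end{equation}
\end{lemma}

\begin{proof}
Write $U(2\pi)=e^{-2\pi iG}$, with $G$ self-adjoint and $\norm G\leq\frac12$. The formula $(\mathcal Ju_0)(t)=U(t)e^{itG}u_0$ defines an isometry $\mathcal J:L^2\to\cH$, and \eqref{eq} gives $K\mathcal J=\mathcal JG$. Hence $\mathcal J$ intertwines the Borel functions of $G$ and $K$.

Finitely many of the intervals $I=(\mu-r_\mu/4,\mu+r_\mu/4)$ cover $[-\frac12,\frac12]$. By linearity we may assume that $u_0=1_I(G)u_0$ for one of them. Then $F=\mathcal Ju_0$ satisfies $F=1_I(K)F$. Consider the bounded operators
$$A_1=\jap x^{-\sigma}(1-\Pi)1_I(K),\qquad A_2=\jap x^{-\sigma}\Pi|K-\mu|^{\sigma/2}1_I(K).$$
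Let $J\subset I$ be an interval with center $\mu+\lambda$ and length $\eps>0$, and put $z=\lambda+i\eps$. On the range of $1_J(K)$, the operators $K-\mu-z$ and $K-\mu$ have norms at most $2\eps$ and $2|z|$. Thus \eqref{res} gives $\norm{A_i1_J(K)}^2\leq C|J|$, and this extends at once to all intervals $J$. By Kato's theorem (\cite{Ka}, \cite[Theorem XIII.25]{RS}), such a bound implies
\begin{equation}\label{kato}
\int_\R\norm{A_ie^{-isK}F'}^2ds\leq C\norm{F'}^2,\quad F'\in\cH,\ i=1,2.
\end{equation}

Let $(\psi_j)$ be an orthonormal basis of $\cN_\mu$. We define $a_j$ and $Z$ by
$$\Pi e^{-is(K-\mu)}F=\sum_ja_j(s)\psi_j,\qquad Z(s,\cdot)=(1-\Pi)e^{-isK}F.$$
Clearly $a_j$ is smooth and $|a_j|\leq\norm{u_0}$. We may write $(e^{-ih(K-\mu)}-1)F=|K-\mu|^{\sigma/2}1_I(K)F_h$ with $\norm{F_h}\leq2h^{\sigma/2}\norm F$. So \eqref{kato} bounds $a_j(\cdot+h)-a_j$ in $L^2(\R)$ by $Ch^{\sigma/2}\norm{u_0}$. Replacing $F$ by $(K-\mu)F$ gives the same bound for the derivative.

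Likewise, \eqref{kato} applied to $F$ and $KF$ gives $\norm Z_{H^1(\R;\cH_{-\sigma})}\leq C\norm{u_0}$. Explicitly,
$$Z(s,t)=U(t)e^{i(t-s)G}u_0-\sum_ja_j(s)e^{-i\mu s}\psi_j(t),$$
so \eqref{dec} holds with $v(t)=Z(t,t)$. By periodicity in $t$ and Sobolev's inequality in $s$,
$$\int_\R\norm{v(t)}_{-\sigma}^2dt=\int_0^{2\pi}\sum_{n\in\mathbb Z}\norm{Z(t+2\pi n,t)}^2_{-\sigma}dt\leq C\int_0^{2\pi}\norm{Z(\cdot,t)}^2_{H^1(\R;L^2_{-\sigma})}dt\leq C\norm{u_0}^2.\qedhere$$
\end{proof}

\subsection{Construction of correctors}
Put $P=1-\chi(D)$ and $\phi_j=e^{-i\mu_jt}P\psi_j$. From now on $K_0$ also denotes the differential operator $-i\pd_t-\Delta$ on $\R\times\R^d$. The term $a_j'\phi_j$ need not decay fast enough in $x$ to serve as a source in the local smoothing estimate. We remedy this by averaging $a_j$ over a time of order $|x|$.

\begin{lemma}\label{l6}
For each $j$ there is $\Phi_j\in C(\R;H^{k+1/2})$ such that
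$$\norm{\Phi_j}_{L^\infty(\R;H^{k+1/2})}+\norm{\Phi_j-a_j\phi_j}_{L^2(\R;H^{k+1}_{-\sigma})}+\norm{K_0\Phi_j-a_jK_0\phi_j}_{L^2(\R;H^k_\tau)}\leq C\norm{u_0}.$$
\end{lemma}

\begin{proof}
We drop the index $j$. By Lemma \ref{l3} we have $\Delta\psi^\flat\in H^k_\sigma$, hence $P\psi^\flat\in H^{k+2}_\sigma$. Therefore $P\psi\in L^2(\T;H^{k+1}_{\sigma-1})$ and $(K_0-\mu)P\psi=-PV\psi\in L^2(\T;H^k_\sigma)$.

Put $\phi^0=\chi\phi$ and $\phi^l=(\chi_{2^l}-\chi_{2^{l-1}})\phi$ for $l\geq1$. On every time interval $J$ of length $2\pi$,
$$\norm{\phi^l}_{L^2(J;H^{k+1})}\leq C2^{l(1-\sigma)},\qquad\norm{K_0\phi^l}_{L^2(J;H^k)}\leq C2^{-l\sigma}.$$
Apply the embedding of $L^2(J;H^{k+1})\cap H^1(J;H^k)$ in $C(\overline J;H^{k+1/2})$ (see \cite[Chapter 1, Theorem 3.1]{LM}) to $e^{-it\Delta}\phi^l$. It shows that $\phi^l$ is continuous with values in $H^{k+1/2}$, with norm at most $C2^{l(1-\sigma)}$.

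Set $a^l(t)=2^{-l}\int_0^{2^l}a(t+h)dh$, so that $(a^l)'=2^{-l}(a(\cdot+2^l)-a)$. By \eqref{dec2},
$$\norm{a^l}_{L^\infty}\leq C\norm{u_0},\qquad\norm{a^l-a}_{H^1}+2^l\norm{(a^l)'}_{H^1}\leq C2^{l\sigma/2}\norm{u_0}.$$
We define $\Phi=\sum_la^l\phi^l$. The series converges uniformly in $H^{k+1/2}$, which gives the first bound. Next,
$$\Phi-a\phi=\sum_l(a^l-a)\phi^l,\qquad K_0\Phi-aK_0\phi=\sum_l\big((a^l-a)K_0\phi^l-i(a^l)'\phi^l\big).$$
We estimate the products period by period, using $\sum_n\sup_{[2\pi n,2\pi(n+1)]}|b|^2\leq C\norm b_{H^1(\R)}^2$ and the fact that $\jap x$ is comparable to $2^l$ on the support of $\phi^l$. In the norms of the statement, the terms of the two series are at most $C2^{l(1-3\sigma/2)}\norm{u_0}$ and $C2^{l(\tau-\sigma/2)}\norm{u_0}$. Both are summable.
\end{proof}

\subsection{Completion of the proof}
We recall the local smoothing estimate. If $y\in C(\R;L^2)$, then
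\begin{equation}\label{kpv}
\norm{|D|^{1/2}y}_{L^\infty(\R;L^2)}+\norm{\nabla y}_{L^2(\R;L^2_{-\tau})}\leq C\big(\norm{|D|^{1/2}y(0)}+\norm{K_0y}_{L^2(\R;L^2_\tau)}\big).
\end{equation}
For $d=1$ this follows from the $L^\infty_xL^2_t$ and $L^1_xL^2_t$ estimates of \cite[Section 2]{KPV}, since $\tau>\frac12$. For $d\geq2$ one applies the one-dimensional estimate to $e^{-it(\Delta-\pd_{x_i}^2)}y$ in the variable $x_i$, and sums over $i$.

Let $\norm{u_0}_{H^{k+1/2}}\leq1$ and $u(t)=U(t)u_0$. With the notation of Lemmas \ref{l5} and \ref{l6}, put
\begin{equation}\label{y1}
y=Pu-\sum_j\Phi_j=Pv-\sum_j(\Phi_j-a_j\phi_j).
\end{equation}
Then $y\in C(\R;L^2)$, and its norms in $L^\infty(\R;L^2)$ and $L^2(\R;L^2_{-\sigma})$ are bounded by a constant, as is $\norm{y(0)}_{H^{k+1/2}}$. Since $K_0\phi_j=-e^{-i\mu_jt}PV\psi_j$, we have
\begin{equation}\label{y2}
K_0y=-PVv-\sum_j(K_0\Phi_j-a_jK_0\phi_j).
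\end{equation}

Suppose that $\norm v_{L^2(\R;H^m_{-\sigma})}\leq C$ for some integer $m\leq k$. This is true for $m=0$ by \eqref{dec2}. From \eqref{hyp}, \eqref{y2} and Lemma \ref{l6} we get $\norm{K_0y}_{L^2(\R;H^m_\tau)}\leq C$. Applying \eqref{kpv} to $\pd_x^\alpha y$ for $|\alpha|\leq m$, we obtain
$$\norm y_{L^\infty(\R;H^{m+1/2})}+\norm y_{L^2(\R;H^{m+1}_{-\sigma})}\leq C.$$
By \eqref{y1}, $Pv$ is bounded in $L^2(\R;H^{m+1}_{-\sigma})$. So is $\chi(D)v$, and hence $v$.

By induction we reach $m=k$, so that $u=\chi(D)u+y+\sum_j\Phi_j$ is bounded in $H^{k+1/2}$ uniformly in time. This is \eqref{bound} for $s=k+\frac12$. Interpolation with the conservation of the $L^2$ norm completes the proof of Theorem \ref{t1}.

\section{GO solutions}\label{s4}

In this section potentials need not be periodic, and we write $U_V$ for the propagator of \eqref{eq}. Let $V$ be real with $|V|\leq C\jap x^{-\rho}$, $\rho>1$, and let $\hat g\in C_c^\infty(\R^d\setminus\{0\})$. By non-stationary phase, $\norm{\jap x^{-\rho}e^{it\Delta}g}=O(t^{-\rho})$. Hence $\Omega_Vg=\lim_{t\to+\infty}U_V(t)^{-1}e^{it\Delta}g$ exists by Cook's argument, and
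\begin{equation}\label{cook}
\norm{\Omega_Vg-U_V(T)^{-1}e^{iT\Delta}g}\leq\int_T^\infty\norm{V(t)e^{it\Delta}g}dt.
\end{equation}

We fix a positive radial function $\phi_*\in\cS$ such that $\Delta\phi_*=\phi_*$ for $|x|\leq1$ and for $|x|\geq2$. It is obtained by gluing the regular radial solution of this equation to the Green function of $1-\Delta$. We also fix a nonzero function $h\in C_c^\infty(\R^d)$, with $h\geq0$, supported in the ball $|x-4e_1|<1$. For $\kappa\geq1$ and $\eta\in(0,1]$ we put
$$W_{\kappa,\eta}(t,x)=2\eta\,\frac{h(x)}{\phi_*(x)}\cos\big(\kappa x_1-(\kappa^2+1)t\big).$$
We show that this perturbation carries a fixed fraction of an approximate bound state to frequencies of order $\kappa$, even when $\eta$ is a large negative power of $\kappa$.

\begin{prop}\label{p2}
There is $c_0>0$ such that, for each $M\geq1$, the following holds when $\kappa$ is large enough in terms of $M$. Let $\eta\in[\kappa^{-M},1]$. Let $Q(t,x)$ be real and continuous, vanish for $|x|>2$ and satisfy $|Q|\leq\kappa^M$. Let $\phi\in H^2$ coincide with $\phi_*$ on the support of $h$ and satisfy
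\begin{equation}\label{quasi}
\kappa\eta^{-2}\sup_t\norm{(-\Delta+Q(t)+1)\phi}+2\kappa^{-1}\norm{\nabla\phi}\leq c_0.
\end{equation}
Then there is $g$, with $\norm g=1$ and $\hat g\in C_c^\infty(\R^d)$ supported in $|\xi|\geq\kappa/2$, such that
$$|(\phi,\Omega_{Q+W_{\kappa,\eta}}g)|\geq c_0.$$
\end{prop}

\begin{proof}
We write $W=W_{\kappa,\eta}$. The constants $c$, $C$ below depend only on $h$, $\chi$ and $\phi_*$. The remainders $o(1)$ and $O(\kappa^{-\infty})$ refer to $\kappa\to\infty$ with $M$ fixed, and they are uniform in $\eta$, $Q$ and $\phi$.

\medskip\noindent 1) We begin with the amplitude of the beam. Put $h_\kappa=\chi(4D/\kappa)h$, so that $h_\kappa-h=O(\kappa^{-\infty})$ in $\cS$ and $\hat h_\kappa$ is supported in $|\xi|\leq\kappa/2$. Set
$$b(s,x)=(e^{is\Delta}h_\kappa)(x-2\kappa se_1),\quad\mbox{i.e.}\quad\hat b(s,\xi)=e^{-is\omega(\xi)}\hat h_\kappa(\xi),\quad\omega(\xi)=|\xi|^2+2\kappa\xi_1.$$
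If $x_1\leq5$ and $\kappa s\geq10$, the $\xi_1$-derivative of $x\cdot\xi-s\omega(\xi)$ has modulus at least $(|x_1|+\kappa s)/3$ on the support of $\hat h_\kappa$. The second derivative is $-2s$. Integration by parts in $\xi_1$ and Plancherel's formula in the other variables give
\begin{equation}\label{b1}
\norm{b(s)}_{L^2(x_1\leq5)}\leq C_N\jap{\kappa s}^{-N},\quad s\geq0,\ N\geq0.
\end{equation}
As $h$ vanishes for $x_1\leq3$, Taylor's formula for $e^{is\Delta}h$ also gives $\norm{b(s)}_{L^2(x_1\leq2)}\leq C_N(s^N+\kappa^{-N})$. Using this for $s\leq\kappa^{-1/2}$ and \eqref{b1} for larger $s$, we find
\begin{equation}\label{b2}
\int_0^\infty(1+s)\norm{b(s)}_{L^2(x_1\leq2)}ds=O(\kappa^{-\infty}).
\end{equation}

\medskip\noindent 2) We seek an approximate solution of the form $\tilde u=e^{it}\phi+v_1+v_2$, where
$$v_1(t)=-i\eta\,e^{i\kappa(x_1-\kappa t)}\int_0^tb(s)ds,\qquad v_2(t)=-\eta\,e^{i(\kappa^2+2)t}(-\Delta+\kappa^2+2)^{-1}(he^{-i\kappa x_1}).$$
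A direct computation gives
$$(i\pd_t+\Delta)(v_1+v_2)=We^{it}\phi+\eta(h_\kappa-h)e^{i\kappa(x_1-\kappa t)},$$
and consequently
$$(i\pd_t+\Delta-Q-W)\tilde u=-e^{it}(-\Delta+Q+1)\phi+\eta(h_\kappa-h)e^{i\kappa(x_1-\kappa t)}-(Q+W)(v_1+v_2).$$
We have $\norm{v_2(t)}\leq C\eta\kappa^{-2}$. Moreover $\norm{Qv_2}=O(\kappa^{-\infty})$, by the exponential decay of the resolvent kernel. For $t\geq0$, \eqref{b1}--\eqref{b2} give $\norm{Wv_1}\leq C\eta^2\kappa^{-1}$ and $\norm{Qv_1}=O(\kappa^{-\infty})$.

Let $\beta\in(0,1]$ be a constant to be chosen, and put $T=\beta^2\kappa\eta^{-2}$. For large $\kappa$ we have $1\leq T\leq\kappa^{2M+1}$. By Duhamel's formula,
\begin{equation}\label{b3}
\norm{U_{Q+W}(T)\phi-e^{iT}\phi-v_1(T)}\leq\kappa\eta^{-2}\sup_t\norm{(-\Delta+Q(t)+1)\phi}+C\beta^2+o(1).
\end{equation}

\medskip\noindent 3) We bound $v_1(T)$ from below. Since $\hat h(0)>0$, there is a fixed $r>0$ such that $|\hat h_\kappa|\geq c$ on the cube $[-r,r]^d$ for large $\kappa$. On each segment of this cube parallel to $e_1$, the function $\omega$ covers $[-1,1]$ and its derivative lies in $(0,3\kappa]$. Hence $|\omega|\leq1/T$ on a subset of the cube of measure at least $c/(\kappa T)$. There we have $|\int_0^Te^{-is\omega}ds|\geq T/2$. Plancherel's formula yields
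\begin{equation}\label{b4}
\norm{v_1(T)}\geq c\,\eta\,(T/\kappa)^{1/2}=c\beta.
\end{equation}

\medskip\noindent 4) Put $g=e^{-iT\Delta}v_1(T)/\norm{v_1(T)}$. Its Fourier transform is smooth and supported in $|\xi-\kappa e_1|\leq\kappa/2$. In particular $|(\phi,e^{iT\Delta}g)|\leq2\kappa^{-1}\norm{\nabla\phi}$. For $t\geq T$ we have
$$e^{i(t-T)\Delta}v_1(T)=-i\eta\,e^{i\kappa(x_1-\kappa t)}\int_{t-T}^tb(s)ds.$$
So \eqref{b1}, \eqref{b2} and \eqref{b4} give
$$\int_T^\infty\norm{(Q+W)e^{it\Delta}g}dt\leq\frac C\beta\int_0^\infty s\Big(\kappa^M\norm{b(s)}_{L^2(x_1\leq2)}+\norm{b(s)}_{L^2(x_1\leq5)}\Big)ds=o(1).$$
Combining this with \eqref{cook}, \eqref{quasi}, \eqref{b3} and \eqref{b4}, we obtain
$$|(\phi,\Omega_{Q+W}g)|\geq c\beta-C\beta^2-c_0-o(1).$$
It remains to take $\beta=\min(1,c/(2C))$ and $c_0=c\beta/6$.
\end{proof}

\section{Proof of Theorem \ref{t2}}\label{s5}

We take $\rho=2$ in case a) and $\rho\in(1,2)$ in case b). The potential has the form
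$$V=\sum_{j\geq1}\big(Q_j(x)+W_j(t,x)\big),$$
where the $j$-th term is supported in a shell $r_j\leq|x|\leq5R_j$, with $r_1=1$, $R_j\geq4r_j$ and $r_{j+1}>5R_j$. We denote by $V_j$ the sum of the first $j$ terms, and put $V_0=0$.

\subsection{The inductive step}
Suppose that $V_{j-1}$ and $r_j$ are given. Let $R\geq4r_j$ and $n\geq j+1$ be integers, to be chosen below. Identifying radial functions with functions of $r=|x|$, we put
$$\vartheta(r)=4r^{-\rho/2}(\chi_{R/2}-\chi_{r_j})(r),\qquad\phi_j(x)=R^{-d/2}\phi_*(x/R)\exp\Big(-\int_{|x|}^\infty\vartheta(r)dr\Big).$$
The function $\vartheta\geq0$ is supported in $[r_j,R]$ and satisfies $|\vartheta^{(m)}|\leq C_mr^{-\rho/2-m}$. We define
$$Q_j=\frac{\Delta\phi_j}{\phi_j}-\frac1{R^2}=\frac1{R^2}\Big(\frac{\Delta\phi_*}{\phi_*}-1\Big)\Big(\frac xR\Big)+\vartheta'+\frac{d-1}r\vartheta+\vartheta^2+\frac{2\vartheta}R\,\frac{\pd_r\phi_*}{\phi_*}\Big(\frac xR\Big).$$
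Thus $(-\Delta+Q_j+R^{-2})\phi_j=0$. The potential $Q_j$ is supported in $r_j\leq|x|\leq2R$. It consists of a well at distance $R$ and of a barrier which screens this well from $V_{j-1}$.

Next we put $\lambda_j=(n-R^{-2})^{1/2}$, $\kappa=\lambda_jR$, $\eta=n^{-j}$ and
$$W_j(t,x)=R^{-2}W_{\kappa,\eta}\Big(\frac t{R^2},\frac xR\Big)=\frac2{n^jR^2}\,\frac h{\phi_*}\Big(\frac xR\Big)\cos(\lambda_jx_1-nt).$$
This function is $2\pi$-periodic in time and supported in $3R\leq|x|\leq5R$. Since $\rho\leq2$, we have
\begin{equation}\label{e1}
|\pd^\alpha Q_j|\leq C_\alpha\jap x^{-\rho-|\alpha|},\quad|\pd_t^a\pd_x^\alpha W_j|\leq C_\alpha n^{a+|\alpha|-j}\jap x^{-2},\quad\norm{\pd^\alpha\phi_j}_m\leq C_{\alpha,m}R^m
\end{equation}
for all $a$, $\alpha$ and $m\geq0$, with constants independent of $j$, $r_j$, $R$ and $n$. The shells being disjoint, there is a constant $C_0$, independent of all our choices, such that $|V_j|\leq C_0\jap x^{-\rho}$.

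We want to apply Proposition \ref{p2} to
$$\phi(x)=R^{d/2}\phi_j(Rx),\qquad Q(t,x)=R^2(V_{j-1}+Q_j)(R^2t,Rx).$$
We have $\phi=\phi_*$ for $|x|\geq1$. The potential $Q$ vanishes for $|x|>2$, and $|Q|\leq C_0R^2\leq\kappa^3$ for large $R$. Moreover $\sup_t\norm{(-\Delta+Q+1)\phi}=R^2\sup_t\norm{V_{j-1}\phi_j}$, and $V_{j-1}$ is supported in $|x|\leq r_j$. So the left hand side of \eqref{quasi} is at most
\begin{equation}\label{e2}
Cn^{2j+1}R^3\exp\Big(-4\int_{2r_j}^{R/2}r^{-\rho/2}dr\Big)+Cn^{-1/2}.
\end{equation}

In case a), the exponential equals $(4r_j/R)^4$. We first choose $n$ so that the second term of \eqref{e2} is at most $c_0/2$. All the hypotheses of Proposition \ref{p2} then hold with $M=3$ when $R$ is large.

In case b), we take $n=R^j$. The exponential decays faster than any power of $R$, and $\eta=R^{-j^2}\geq\kappa^{-j^2}$. The hypotheses then hold with $M=j^2+3$ when $R$ is large.

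In both cases we fix such a value $R=R_j$. After undoing the scaling, Proposition \ref{p2} provides $g_j$, with $\hat g_j\in C_c^\infty(\R^d)$, such that
$$\norm{g_j}=1,\qquad\operatorname{supp}\hat g_j\subset\{|\xi|\geq\lambda_j/2\},\qquad|(\phi_j,\Omega_{V_j}g_j)|\geq c_0.$$

Finally we choose $r_{j+1}>5R_j$. Let $V'$ be any real potential with $|V'|\leq C_0\jap x^{-\rho}$ which equals $V_j$ for $|x|<r_{j+1}$. By \eqref{cook} and Duhamel's formula,
$$\norm{\Omega_{V'}g_j-\Omega_{V_j}g_j}\leq2C_0\int_T^\infty\norm{\jap x^{-\rho}e^{it\Delta}g_j}dt+C_0Tr_{j+1}^{-\rho},\quad T>0.$$
Taking first $T$ and then $r_{j+1}$ large, we make the right hand side smaller than $c_0/(2\norm{\phi_j})$. This ends the inductive step.

\subsection{Completion of the proof}
The final potential $V$ is an admissible choice of $V'$ at each step. Therefore
\begin{equation}\label{e3}
|(\phi_j,\Omega_Vg_j)|\geq c_0/2,\quad j\geq1.
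\end{equation}
For fixed $a$ and $\alpha$, the factor $n^{a+|\alpha|-j}$ in \eqref{e1} is at most $1$ for all but finitely many $j$. So $V$ satisfies the bounds stated in a). In case b), we also have $\jap x\leq6R_j\leq6n$ on the support of $W_j$. Hence $\sum_jW_j\in C^\infty(\T;\cS)$, and $\sum_jQ_j$ satisfies the required symbol estimates.

For $s>0$, the support property of $\hat g_j$ gives $\norm{U(t)u_0}_{H^s}\geq(\lambda_j/2)^s|(U(t)u_0,e^{it\Delta}g_j)|$. Consequently
\begin{equation}\label{e4}
\liminf_{t\to+\infty}\norm{U(t)u_0}_{H^s}\geq\sup_j|\Lambda_{j,s}(u_0)|,\qquad\Lambda_{j,s}(u_0)=(\lambda_j/2)^s(u_0,\Omega_Vg_j).
\end{equation}

Let $\mathcal X=H^\infty$ in case a) and $\mathcal X=\cS$ in case b). In case a), the sequence $(\phi_j)$ is bounded in $\mathcal X$ by \eqref{e1}, and $\lambda_j\to\infty$. In case b), each seminorm of $\phi_j$ is bounded by a fixed power of $R_j$, whereas $\lambda_j\geq R_j^{j/2}/2$. In both cases $\lambda_j^{-s}\phi_j\to0$ in $\mathcal X$. By \eqref{e3}, the family of continuous linear forms $(\Lambda_{j,s})_j$ is thus not equicontinuous on $\mathcal X$.

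By the Banach--Steinhaus theorem, the right hand side of \eqref{e4} is infinite for all $u_0$ in a residual subset of $\mathcal X$. Intersecting these subsets over $s=1,\frac12,\frac13,\ldots$, we obtain \eqref{growth}. This proves Theorem \ref{t2}.

\end{document}
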